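# List Decoding up to Capacity in Quasi-Linear Time and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rate $R$ and every $\varepsilon>0$ we construct explicit codes over a constant alphabet that can be list decoded from a $1-R-\varepsilon$ fraction of errors, deterministically, in time $N\,\mathrm{polylog}\,N$ and space $\mathrm{polylog}\,N$. The list size is at most $2/\varepsilon$. The best previous bounds were time $N^{1+\tau}$ and space $N^{\tau}$. To our knowledge, our bounds were not known for any asymptotically good code, even for randomized unique decoding. The same codes can be encoded in time $N^{1+\tau}$ and polylogarithmic space. The results extend to list recovery.

## 1. Introduction

Algorithms have random access to a read-only input and write their output sequentially. Space means working memory. We write $\delta(\cdot,\cdot)$ for relative Hamming distance, and logarithms are binary. A code is *$(\rho,\ell,L)$-list recoverable* if, for any sets $S_1,\dots,S_N$ of size at most $\ell$, at most $L$ codewords $c$ have $c_i\in S_i$ for all but a $\rho$ fraction of the $i$. List decoding is the case $\ell=1$.

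### Previous results

- Cook and Moshkovitz constructed good codes with deterministic unique decoders running in time $N^{1+o(1)}$ and space $N^{o(1)}$ [CM25]. They then list decoded low-rate codes in time $N^{1+\tau}$ and space $N^\tau$ [CM26].
- Fathollahi, Ron-Zewi and Wootters [FRW] reached capacity in time $N^{1+\tau}$ and space $N^\tau$. Their list size bound is an iterated exponential in the inverse gap to capacity.
- All these decoders derandomize locally correctable codes. The best known good locally decodable codes make $\exp(O(\sqrt{\log N\log\log N}))$ queries [KMRS], so this route does not give quasi-linear time even with randomness.
- Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP] constructed *approximate* locally list decodable codes with polylogarithmic query complexity. Their decoders are randomized and their rate is a small constant.
- A different family of good codes can be encoded in time $N^{1+o(1)}$ and polylogarithmic space [CM24]. Finding one code with both a time- and space-efficient encoder and decoder was posed as an open problem in [Mos].

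### Our results

**Theorem 1.** There is an absolute constant $c$ with the following property. Fix $R,\varepsilon>0$ with $R+\varepsilon<1$, and fix $\ell\ge1$. Let $n$ be a sufficiently large power of four, and let $K$ be a power of four with $(\log n)^c\le K\le n^{1/c}$. There is an $\mathbb F_2$-linear code $\mathrm{Enc}:\mathbb F_2^n\to\Sigma^N$, with $|\Sigma|=O(1)$, rate at least $R$ and distance at least $1-R-\varepsilon$, such that:

1. The code is $(1-R-\varepsilon,\ell,O(1))$-list recoverable. For $\ell=1$ the list size is at most $2/\varepsilon$.
2. A deterministic algorithm outputs exactly the messages on the list in time $NK^{O(1)}$ and space $K^{O(1)}$.
3. A deterministic algorithm encodes in time $NK^{O(1)}(\log N)^{O(\log N/\log K)}$ and space $K^{O(1)}$.

The algorithms are uniform, and the constants in the exponents are absolute.

Taking $K=(\log n)^{\Theta(1/\tau)}$ or $K=\exp(\Theta(\sqrt{\log n\log\log n}))$ gives the following.

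**Corollary 2.**

(a) For every $\tau\in(0,1]$, such codes can be list decoded in time $N(\log N)^{O(1/\tau)}$ and encoded in time $N^{1+\tau}$, both in space $(\log N)^{O(1/\tau)}$.

(b) There are such codes whose encoder and list decoder both run in time $N^{1+o(1)}$ and space $N^{o(1)}$.

The decoding time and space in (a) are optimal up to polylogarithmic factors, and list size of order $1/\varepsilon$ is necessary (see [JMST]). Part (b) answers the question from [Mos]. Writing symbols in binary gives good binary codes with the same resource bounds. We do not obtain an encoder that has both quasi-linear time and polylogarithmic space, and we have not optimized exponents.

### Outline and sources of ideas

**Exact decoding without a locally decodable code (Section 3).** It suffices that symbols are cheap to decode *on average*. We first turn errors into erasures by derandomizing the nested tests of Kumar–Mon [KM] and Cohen–Yankovitz [CY], applied to a chain of syndromes in the style of Spielman [Spi]. We then peel the erasures, storing one seed per round as in [CM25]. The new point is to allow time about $1/\mu$ per erased symbol when the erasure density is $\mu$. Lossless expansion then makes the costs of successive rounds add instead of multiply.

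**Approximate list recovery at rate near one (Section 4).** As in [DHIP], we propagate information along explicit paths in a matrix group of the kind used by Kaufman and Oppenheim [KO]. Our propagation rule uses the equivalence classes of Hemenway and Wootters [HW]. It loses agreement only additively and needs no distance from the local codes. We derandomize the starting point by merging candidates up a tree and sparsifying them in a Hilbert space, using the greedy form of Maurey's sampling argument known as herding [CWS].

Section 5 combines these with the Alon–Edmonds–Luby (AEL) transformation [AEL].

## 2. Conventions and tools

Throughout, $n$ is sufficiently large and the constant $c$ is chosen last. A computation is **efficient** if it is deterministic and uses time $nK^{O(1)}$ and space $K^{O(1)}$. A word is **local** if each of its symbols can be computed in time $K^{O(1)}$ from the decoder's input and $K^{O(1)}$ stored bits.

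**Column search.** Suppose a table of numbers can be generated row by row efficiently, and its number of columns is a power of two. Then we can efficiently find a column whose sum is at least the average, or one whose sum is at most the average. We repeatedly keep the better half of the columns, using one pass per halving.

We use four known results.

**Fact A** (Margulis, Gabber–Galil; see [HLW, §8]). For $\lambda<1/2$ there are $\Delta=\lambda^{-\Theta(1)}$ explicit invertible affine maps of $\mathbb Z^2$, with $\Delta$ a power of four, such that the following holds. For every $r$, their reductions modulo $r$ define a $\Delta$-regular bipartite multigraph on two copies of $\mathbb Z_r^2$ with normalized second singular value at most $\lambda$.

The maps are the words of a suitable even length in the eight standard generators. We use two standard consequences.

- *Mixing.* Sets $A,B$ on opposite sides span at most $\Delta(|A||B|/r^2+\lambda\sqrt{|A||B|})$ edges.
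- *Sampling.* If at most an $s$ fraction of one side is marked, then at most a $\lambda^2/\nu^2$ fraction of the other side has more than an $s+\nu$ fraction of marked neighbors.

**Fact B** [GUV, Theorem 3.3]. Let $F$ be irreducible of degree $\nu$ over $\mathbb F_Q$. For $y\in\mathbb F_Q$ and a polynomial $f$ of degree less than $\nu$, put
$$\Gamma_y(f)=\big((f^{h^i}\bmod F)(y)\big)_{0\le i<m}.$$
Every set $S$ of at most $h^m$ such polynomials satisfies $\sum_y|\Gamma_y(S)|\ge(Q-\nu hm)|S|$.

When $Q$ and $h$ are powers of two, each $\Gamma_y$ is $\mathbb F_2$-linear, as observed by Cheraghchi. In characteristic two, $F$ can be found deterministically in polynomial time (Shoup).

**Fact C** ([ST], in the form of [FRW, Theorem 6.2]). For all $\xi\in(0,1)$ and $\ell$ there are $a,L$ and $\rho>0$ such that, for every large length divisible by a certain constant, there is a linear code over $\mathbb F_{2^a}$ of rate at least $1/(1+\xi/2)$ and distance greater than $4\rho$ that is $(2\rho,\ell,L)$-list recoverable. Construction and list recovery take deterministic polynomial time, with an absolute exponent.

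A **piece code** encodes $B$ bits with this code, padding with zeros as needed, and cuts the result into equal pieces made of whole symbols. We use either at most $\sqrt B$ pieces, or an odd square number of pieces of constant size. For large $B$, the total length is at most $(1+\xi)B$ bits. With pieces as symbols, the code has distance greater than $2\rho$ and is $(\rho,\ell,L)$-list recoverable.

The **AEL code** of an outer code, an inner code of length $\Delta$, and a $\Delta$-regular bipartite graph is defined as follows. Each left vertex encodes one outer symbol and sends one inner symbol along each edge. The tuple received at a right vertex is one codeword symbol.

**Fact D** [KRSW, CZ, JMST]. Fix $R,\varepsilon',\ell,k$ with $R+4\varepsilon'<1$. There is $\ell'$ such that, for all $a$ and all large $\Delta$, there is an $\mathbb F_2$-linear inner code of length $\Delta$ with these properties:

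- Its rate is at least $R+\varepsilon'$, and its number of message bits is divisible by $a$.
- It is $(1-R-3\varepsilon',\ell,\ell')$-list recoverable.
- Suppose the outer code has distance at least $\delta_{\rm out}$ and the graph has $\lambda\le\varepsilon'\delta_{\rm out}/(6(k+1)^{k+1})$. Then any word $y$ and distinct AEL codewords $c_0,\dots,c_t$, with $t\le k$, satisfy
$$\sum_{i=0}^t\delta(y,c_i)\ge t(1-R-4\varepsilon').\tag{1}$$

Here the inner code is a folded Reed–Solomon code over $\mathbb F_{2^e}$, with $a\mid e$, large folding, and rate between $R+\varepsilon'$ and $R+2\varepsilon'$. Its list recovery bound is from [KRSW]. The theorem of [CZ], applied to its puncturings, shows that it is average-radius list decodable with erasures. The main theorem of [JMST] then gives (1).

## 3. Exact decoding from few errors

### 3.1 Parity checks

Put $\gamma=1/(10^4\log n)$.

**Lemma 3.** There is a power of two $D$ with $1/\gamma\le D\le(\log n)^{O(1)}$ such that the following holds. Let $W,b$ be powers of four with $D^2\le W\le b\le n$, and let $\theta=W^{-4}/16$. There are $D$ partitions of $[b]$ into numbered cells of size $W$. The cell of an element and the elements of a cell are computable in time $W^{O(1)}$.

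Write $C_\sigma(v)$ for the cell of $v$ in partition $\sigma$. For every $E\subseteq[b]$ with $|E|\le\theta b$, there is $\mathcal G\subseteq E\times[D]$ with $|\mathcal G|\ge D|E|/8$ such that:

(i) $C_\sigma(v)\cap E=\{v\}$ for all $(v,\sigma)\in\mathcal G$.

(ii) For every $w:[b]\to\mathbb R_{\ge0}$,
$$\sum_{(v,\sigma)\in\mathcal G}\ \sum_{u\in C_\sigma(v)\setminus\{v\}}w(u)\le4\gamma D\big(\|w\|_1+|E|\,\|w\|_\infty\big).$$

*Proof.* Apply Fact A with $\lambda=W^{-2}/8$. We may take its degree $d$ to satisfy $W^2\le d\le W^{c_1}$, for an absolute integer $c_1$. Let $\nu=\log n$, and let $h_0$ be the least power of two that is at least $\nu^2/\gamma$. Put $h=h_0^{2c_1}$, $Q=h_0h$ and $D=2Q$. If $b<W^2$, then $E$ is empty and any partitions work.

*Case $W^2\le b\le d$.* Let $k=b/W^2$, and let $m\ge1$ be minimal with $h^m\ge k$. Embed $[b]=\mathbb F_2^{\log b}$ linearly in $\mathbb F_Q^\nu$ and apply Fact B. We have $\nu hm\le\gamma Q$. Since $Q\le\sqrt W$, we also have
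$$Q^m\le Qk^{1+1/(2c_1)}\le Qk\sqrt W\le b/W.$$
So the kernel of each $\Gamma_y$ on $[b]$ contains a subspace of size $W$. Its cosets form partition $y$. These partitions refine the fibers of the $\Gamma_y$, so a set $S$ with $|S|\le k$ meets at least $(1-\gamma)Q|S|$ cells in total. Consequently:

> (†) At most $2\gamma Q|S|$ pairs $(u,\sigma)\in S\times[Q]$ have another element of $S$ in $C_\sigma(u)$.

Let $0<|E|\le k/2$, and let $\mathcal G_E$ consist of all pairs satisfying (i). By (†), $|\mathcal G_E|\ge Q|E|/2$.

Sort $[b]\setminus E$ by decreasing weight and cut it into groups $Y_1,Y_2,\dots$ of size $|E|$, the last possibly smaller. A pair $(u,\sigma)$ occurs at most once in the sum in (ii). By (†) applied to $E\cup Y_i$, at most $4\gamma Q|E|$ terms have $u\in Y_i$. Also $|E|\max_{Y_{i+1}}w\le\sum_{Y_i}w$. Hence the sum over $\mathcal G_E$ is at most
$$4\gamma Q\big(\|w\|_1+|E|\,\|w\|_\infty\big).\tag{2}$$
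Since $\theta b\le k/2$, listing each partition twice proves this case.

*Case $b>d$.* Identify $[b]$ with the edges of the degree-$d$ graph with $b/d$ vertices on each side. Partition the $d$ edges at each vertex as above. This gives $Q$ partitions of $[b]$ from each side.

Call a vertex *heavy* if it meets more than $d/(2W^2)$ edges of $E$. Each side has at most $2W^2|E|/d$ heavy vertices. By mixing, the number of edges joining two heavy vertices is at most
$$(4W^4\theta+2\lambda W^2)|E|=|E|/2.$$
So at least half of $E$ has an endpoint that is not heavy.

At each vertex that is not heavy, apply the first case to its edges in $E$. Let $\mathcal G$ be the union of the resulting sets. Then $|\mathcal G|\ge Q|E|/4=D|E|/8$. Summing (2) over these vertices gives (ii), because each edge has two endpoints. ∎

### 3.2 The chain of a message

Choose a power of two $P\in[\log n,4\log n]$ such that $DP$ is a power of four. Set
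$$W=KDP\le K^2,\qquad\theta=W^{-4}/16,\qquad\theta_0=\theta/4,\qquad n_j=n/K^j.$$
Let $J$ be minimal with $\theta_0n_J<1$. Then $n_J\ge1$ and $1\le J\le\log n/\log K$.

An *interval of depth $s$* has the form $[i4^{-s},(i+1)4^{-s})\subseteq[0,1)$. Identify the positions of a string of length $n_j$ with the intervals of length $1/n_j$. Write $h[I]$ for the substring of $h$ inside $I$. A **block** is a pair $(j,I)$ with $j<J$ and size $b=n_j|I|\ge W$.

The **chain** of $x\in\mathbb F_2^n$ consists of strings $h_j\in\mathbb F_2^{n_j}$ for $0\le j\le J$, with $h_0=x$. For each block $(j,I)$, apply Lemma 3 to $h_j[I]$ and take the parity of each cell. This gives $Db/W=n_{j+1}|I|/P$ bits. Store them in the positions of $h_{j+1}[I]$ that are congruent to the depth of $I$ modulo $P$. Different blocks use different positions, and unused positions hold zero. A **check** is a cell together with its parity bit.

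A **handle** for a chain is a procedure that returns any requested bit of it. It is described by $K^{O(1)}$ stored bits, may read the decoder's input, and uses space $K^{O(1)}$. Its running times, *summed over all bits of the chain*, total $nK^{O(1)}$.

**Proposition 4.** Given local words $y_0,\dots,y_J$ with $\delta(y_j,h_j)\le\delta_1:=W^{-12}$ for all $j$, we can efficiently construct a handle for the chain.

The proof occupies the next two subsections.

### 3.3 From errors to erasures

Call a block of size $b$ *alarmed* if the words $y_j$ violate more than $D\theta_0b/16$ of its checks. We first find a small, locally recognizable set of *flagged* blocks that contains every alarmed block.

Fix a level $j$ and a depth. Form the 0/1 table whose rows are the blocks, whose columns are the check numbers, and whose entries record violations. Of the $Dn_j/W$ checks, at most $D\delta_1n_j+\delta_1n_{j+1}$ are violated. So the table has density at most $\beta=2W\delta_1$. Each alarmed row has density at least $p=\theta_0W/16$.

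We choose columns greedily. Let $U$ be the set of alarmed rows with no 1 in a chosen column. Membership in $U$ is decided by scanning the row. While $U\ne\emptyset$, let $u(i)$ be the density of column $i$ on $U$, and let $f(i)$ be its density on all rows. The average of
$$u(i)-\frac p{2\beta}f(i)$$
is at least $p/2$. Column search finds $i$ with value at least $p/2$. This column has $u(i)\ge p/2$ and $f(i)\le2\beta/p$. After $O(p^{-1}\log n)$ choices, $U$ is empty.

Store the chosen columns, and flag each block that violates a check in a chosen column. The flagged fraction is $O(\beta p^{-2}\log n)$.

Do this for each of the at most $\log^2n$ pairs of a level and a depth. *Erase* a position of $y_{j_0}$ if its interval lies in a flagged block of some level $j\ge j_0$. This can be decided in time $K^{O(1)}$. Nothing at level $J$ is erased, and at every level the erased fraction is
$$O(\beta p^{-2}\log^3n)=O(W^{-5}\log^3n)\le\theta.$$

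**Claim.** Every unerased bit is correct.

*Proof.* Let $I_0$ be an unerased position at level $j_0$, and let $e(j,I)$ count the errors in $y_j[I]$. We prove
$$e(j,I)\le\theta_0n_j|I|\qquad\text{whenever } j\ge j_0,\ I\supseteq I_0,\ n_j|I|\ge1.$$
We use downward induction on $j$ and, for fixed $j$, induction on the depth. Level $J$ has no errors, because $\delta_1n_J<1$. Depth zero holds by hypothesis.

Otherwise put $b=n_j|I|$. The bound for the parent interval gives $e(j,I)\le4\theta_0b=\theta b$. If $b<W$, this forces $e(j,I)=0$.

If $b\ge W$, Lemma 3(i) gives at least $De(j,I)/8$ cells containing exactly one error. At most $e(j+1,I)\le\theta_0b/K$ of them have a wrong parity bit, and the others give violated checks. The block is not flagged, so it is not alarmed. Therefore
$$De(j,I)/8\le D\theta_0b/16+\theta_0b/K,$$
which gives $e(j,I)\le\theta_0b$.

Finally, $e(j_0,I_0)\le\theta_0<1$. ∎

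### 3.4 Peeling with budgets

Let $V$ be the set of all positions in the chain, so $|V|\le2n$. We now have a local procedure $\mathrm{val}_0$ that returns the correct bit or $\bot$. We construct procedures $\mathrm{val}_1,\mathrm{val}_2,\dots$ that also never return a wrong bit.

Let $E_r=\{v:\mathrm{val}_r(v)=\bot\}$. Let $w_r(v)$ be the number of calls to $\mathrm{val}_0$ made by $\mathrm{val}_r(v)$, with $w_0=1$. While $E_r\ne\emptyset$, put
$$T_r=|V|/|E_r|.$$
For a seed $\sigma\in[D]$, define $\mathrm{val}_{r+1}(v)$ as follows.

1. Run $\mathrm{val}_r(v)$, and return its answer if it is a bit.
2. Otherwise take the depth-zero check with cell $C_\sigma(v)$. Run $\mathrm{val}_r$ on its other positions, including its parity bit.
3. Return $\bot$ if any answer is $\bot$, or as soon as Step 2 would exceed $T_r$ calls to $\mathrm{val}_0$. Otherwise return the sum of the answers modulo 2.

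We try all $D$ seeds and keep one that minimizes $|E_{r+1}|$.

**Claim.** $|E_{r+1}|\le\frac{15}{16}|E_r|$.

*Proof.* Assume this for all earlier rounds. Then $r\le16\ln(2n)$. Since $w_{i+1}\le w_i+T_i\mathbf 1_{E_i}$,
$$\|w_r\|_1\le(r+1)|V|,\qquad\|w_r\|_\infty\le1+\sum_{i<r}T_i\le16T_r.\tag{3}$$

Apply Lemma 3 to the part of $E_r$ in each level. This gives at least $D|E_r|/8$ pairs $(v,\sigma)$ whose cells contain no other element of $E_r$. Their parity bits occupy distinct positions. So at most $|E_r|\le D|E_r|/32$ of the pairs have their parity bit in $E_r$.

By Lemma 3(ii), (3) and $\gamma D\ge1$, the cost of completing Step 2, summed over all these pairs, is at most
$$4\gamma D\big(\|w_r\|_1+|E_r|\,\|w_r\|_\infty\big)+\|w_r\|_1\le5\gamma D(r+17)|V|\le D|V|/32.$$
So at most $D|E_r|/32$ pairs exceed the budget $T_r$.

At least $D|E_r|/16$ pairs therefore succeed, and some seed recovers at least $|E_r|/16$ positions. ∎

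After $O(\log n)$ rounds no erasures remain. We store only the seeds and the budgets. The recursion has depth $O(\log n)$, and each frame uses space $K^{O(1)}$, including its budget counter.

Evaluating $\mathrm{val}_r(v)$ takes time $w_r(v)K^{O(1)}$. By (3), trying one seed on all of $V$ makes at most $(r+2)|V|$ calls to $\mathrm{val}_0$. So the construction is efficient and the last procedure is a handle. This proves Proposition 4. ∎

## 4. Approximate list recovery

### 4.1 The group

Let $q$ be the least power of four with $q\ge\log^9n$. For $m\ge2$, let
$$G=\{g\in \mathrm{SL}_6(\mathbb F_q[t]/(t^m)):g\bmod t\text{ is upper unitriangular}\}.$$
The entry $g_{66}$ is determined by the other entries, because its cofactor is a unit. We index $g$ by the coefficients of those entries in order of increasing degree. There are 15 free coefficients in degree zero and 35 in each higher degree. Thus $|G|=q^{35m-20}$. We assume $|G|\le n$, so $m\le\log n$.

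Write $e_{ij}(f)=I+fE_{ij}$. The **generators** are
$$x_i(a)=e_{i,i+1}(a)\quad(1\le i\le5),\qquad x_0(a)=e_{61}(at),\qquad a\in\mathbb F_q.$$
The elements $x_i(a)$ and $x_j(b)$ commute unless $i-j\equiv\pm1\pmod6$.

**Lemma 5.** Every $g\in G$ is a product of at most $T=O(m^3)$ generators, and such a word can be computed in time $(\log n)^{O(1)}$.

*Proof.* Call $e_{ij}(f)$ *allowed* if $i<j$ or $t\mid f$. For $i=1,\dots,5$ in turn, do the following. Add $(1-g_{ii}-g_{i+1,i})/g_{ii}$ times row $i$ to row $i+1$. Then add row $i+1$ to row $i$, which makes $g_{ii}=1$. Clear the rest of column $i$ and row $i$. All these operations are allowed, and the result is $I$. So $g$ is a product of $O(1)$ allowed matrices.

For distinct $i,j,k$ we have $[e_{ik}(f),e_{kj}(f')]=e_{ij}(ff')$. This gives words of constant length for $e_{ij}(a)$ with $i<j$. Starting from $e_{61}(at)$, it gives such words for $e_{i1}(at)$, then for $e_{ij}(at)$ with $i,j\ge2$, and then for $e_{1j}(at)$.

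Splitting the exponent in half recursively gives a word of length $O(d^2)$ for $e_{ij}(at^d)$. Multiplying over the monomials of $f$ finishes the proof. ∎

Let $A_1,A_2$ range over upper unitriangular $3\times3$ matrices over $\mathbb F_q$, and let $B$ range over $\mathbb F_q^{3\times3}$. Define two subgroups of order $q^{15}$:
$$H_0=\left\{\begin{pmatrix}A_1&B\\0&A_2\end{pmatrix}\right\},\qquad H_3=\left\{\begin{pmatrix}A_2&0\\tB&A_1\end{pmatrix}\right\}.$$
The group $H_i$ contains all $x_j(a)$ with $j\ne i$. Let $\Lambda=H_0\cap H_3$, the subgroup with $B=0$. The displayed parametrizations give an isomorphism $H_0\to H_3$ that preserves $\Lambda$ and sends $x_3(a)$ to $x_0(a)$.

**Lemma 6.** For $f:H_0\to[0,1]$ and uniform $h\in H_0$,
$$\mathbb E_h\Big|\mathbb E_{b\in\mathbb F_q,\,\lambda\in\Lambda}f(hx_3(b)\lambda)-\mathbb Ef\Big|\le q^{-1/2}.$$
The same holds in $H_3$ with $x_0$ in place of $x_3$.

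*Proof.* The cosets $h\Lambda$ are indexed by $Z=BA_2^{-1}$. Let $\bar f(Z)$ be the average of $f$ on the coset. Multiplication by $x_3(b)$ changes $Z$ to $Z+buv^{\mathsf T}$. Here $u=(u_1,u_2,1)^{\mathsf T}$ is the last column of $A_1$, and $v^{\mathsf T}=(1,v_2,v_3)$ is the first row of $A_2^{-1}$. The variables $Z,u_1,u_2,v_2,v_3$ are independent and uniform.

Expand $\bar f$ in additive characters, indexed by $\chi\in\mathbb F_q^{3\times3}$. Averaging over $b$ kills the character $\chi$ unless $u^{\mathsf T}\chi v=0$. For $\chi\ne0$, this expression is a nonzero polynomial of degree at most two, so it vanishes with probability at most $2/q$. By Parseval, the mean squared deviation is at most $(2/q)\operatorname{Var}\bar f\le1/q$. ∎

### 4.2 Statement

A **view** is a left coset of $H_0$ or $H_3$. Let $\mathcal A$ be an alphabet of bit strings of length $K^{O(1)}$. Suppose each view $v$ has an ordered list of $L$ functions $v\to\mathcal A$, computable in time $K^{O(1)}$. Repetitions are allowed.

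Call $X:G\to\mathcal A$ **supported** if, for each of the two subgroups, $X|_v$ is on the list for all but a $q^{-2}$ fraction of its cosets $v$.

**Proposition 7.** Fix constants $L$ and $\rho\in(0,1)$. We can efficiently construct $K^{O(1)}$ local words such that every supported word is within distance $\rho/2$ of one of them. Moreover, any family of supported words with pairwise distances greater than $\rho$ has size $O(1)$.

Fix a supported word $X$ for the analysis. The algorithm does not depend on it.

### 4.3 Transporting a guess

Let $\Omega$ be the family of products $x_0(a)x_3(b)\lambda$, indexed by $(a,b,\lambda)\in\mathbb F_q^2\times\Lambda$. The **tile** at $g$ is $g\Omega$. Fixing $a$ gives a *row* of the tile, which lies in the view $gx_0(a)H_0$. Fixing $b$ gives a *column*, which lies in the view $gx_3(b)H_3$.

A **state** is a map $\psi:\Omega\to\mathcal A$. Its *score at $g$* is the fraction of $\omega\in\Omega$ with $\psi(\omega)=X(g\omega)$.

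**Lemma 8.** Given $g$, a generator $s$ and a state at $g$, we can compute a state at $gs$ in time $K^{O(1)}$. The score drops by at most a number $\beta_s(g)\ge0$ that does not depend on the state, and
$$\mathbb E_g\beta_s(g)\le\beta:=q^{-2}+L^Lq^{-1/2}.$$

*Proof.* Suppose $s=x_i(\cdot)$ with $i\in\{2,3,4\}$. Then $s$ lies in $H_0$ and commutes with every $x_0(a)$. So row $a$ of $g\Omega$ and row $a$ of $gs\Omega$ lie in the same view $v$.

The *type* of a position in $v$ records which list members are equal at that position. There are at most $L^L$ types. By a fixed rule, match as many positions as possible in the old row with positions of the same type in the new row.

Consider a matched pair $(u,u')$. If the old state's value at $u$ equals $f(u)$ for some list member $f$, write $f(u')$ at $u'$. Equality of types makes this independent of the choice of $f$. Write zero at all other positions.

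If $X|_v$ is on the list, then correct values at matched positions remain correct. The unmatched fraction is the total variation distance between the type distributions of the two rows. Let $\beta_s(g)$ be the average over rows of this distance plus the indicator that $X|_v$ is not on the list.

Fix $a$ and let $g$ be uniform. Then $v$ is uniform. Conditioned on $v$, each of $gx_0(a)$ and $gsx_0(a)$ is uniform in $v$. Apply Lemma 6 to the indicator of each type, once for each of the two rows. The expected total variation distance is at most $L^Lq^{-1/2}$, as required.

If $i\in\{5,0,1\}$, then $s$ lies in $H_3$ and commutes with every $x_3(b)$. The same argument applies to columns. ∎

### 4.4 Initial guesses

Put $\alpha=\rho/6$, $k_0=\lceil\alpha^{-1}\ln(L^2/\alpha)\rceil$ and $A=L^{k_0}$. These are constants.

**Lemma 9.** At each $g$ we can compute $A$ initial states in time $K^{O(1)}$. For at least a $1-2/q$ fraction of the $g$, one of them has score at least $1-2\alpha$.

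*Proof.* A row *separates* two members of a column's list if they differ somewhere on its intersection with that column. Call the pair *far* if more than an $\alpha$ fraction of the rows separate it. There are at most $qL^2$ far pairs over all columns.

Greedily choose $k_0$ rows, each separating at least an $\alpha$ fraction of the far pairs not yet separated. At most $\alpha q$ far pairs remain. So all but an $\alpha$ fraction of the columns have none.

For each choice of one list index per chosen row, form a state as follows. Fill each column with the first member of its list that agrees with the selected functions on the chosen rows. Use zeros if there is none.

For at least a $1-2/q$ fraction of the $g$, all $2q$ row and column lists contain the restriction of $X$. Select the correct indices in that case. In a column with no remaining far pair, the function used is not separated from $X$ by any chosen row, so it is not far from $X$. The score is therefore at least $1-2\alpha$. ∎

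### 4.5 Merging and sparsifying

Let $G_0=G$, and let $G_j=\{g:g\equiv I\bmod t^j\}$ for $1\le j\le m$. These subgroups are normal, $G_m$ is trivial, and $[G_j:G_{j+1}]\le q^{35}$. Their cosets form a tree of depth $m$.

Let $U_j$ consist of the elements of $G_j$ whose index coefficients of degree greater than $j$ vanish. This is a transversal of $G_{j+1}$ in $G_j$, and it contains $I$. Represent its elements by the words of Lemma 5, using the empty word for $I$.

A **candidate** consists of a root $r\in G$ and one of the $A$ initial states at $r$. It defines a function $z:G\times\Omega\to\mathcal A$. To compute $z(g,\cdot)$, write uniquely
$$r^{-1}g=u_{m-1}\cdots u_1u_0,\qquad u_j\in U_j,$$
and transport the initial state along the corresponding words. This takes time $K^{O(1)}$.

Put $z^*(g,\omega)=X(g\omega)$. For a coset $C$ in the tree, let $\mathrm{agr}_C(z,z')$ be the fraction of $C\times\Omega$ on which $z$ and $z'$ agree. Choose a constant integer $p\ge1$ such that
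$$(1-3\alpha)^p\le\kappa:=\frac{(1-2\alpha)^p}{4A},$$
and put $k=\lceil(2m/\kappa)^2\rceil$.

**Sparsification.** Given a multiset $\mathcal Z$ of $K^{O(1)}$ candidates, we find a multiset $\mathcal Z'$ of $k$ of its members, with repetitions allowed, such that for *every* function $z^*$,
$$\Big|\mathbb E_{z\in\mathcal Z'}\,\mathrm{agr}_C(z,z^*)^p-\mathbb E_{z\in\mathcal Z}\,\mathrm{agr}_C(z,z^*)^p\Big|\le k^{-1/2}.\tag{4}$$

Let $\phi(z)$ be the $p$-th tensor power of the normalized indicator vector of the graph of $z|_{C\times\Omega}$. These are unit vectors, and $\langle\phi(z),\phi(z')\rangle=\mathrm{agr}_C(z,z')^p$. Let $\mu$ be their mean over $\mathcal Z$.

Choose $z_1,\dots,z_k$ in turn, each time minimizing $\|\sum_{i\le l}(\phi(z_i)-\mu)\|^2$. A random choice increases this quantity by at most 1 in expectation, because the cross term has mean zero. So its final value is at most $k$, and Cauchy–Schwarz gives (4).

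The choices depend only on the pairwise agreements within $\mathcal Z$. They can be made in exact rational arithmetic, in time $|C|K^{O(1)}$ and space $K^{O(1)}$.

**The algorithm.** At a leaf $C=\{r\}$, let $\mathcal Z_C$ consist of the $A$ candidates rooted at $r$. At an internal node $C$, take the multiset union of the children's multisets and sparsify it on $C$ to obtain $\mathcal Z_C$. Process the tree depth first. Each level takes total time $|G|K^{O(1)}$, and the space is $K^{O(1)}$.

**Analysis.** Define
$$F_j=\mathbb E_{C\in G/G_j}\ \mathbb E_{z\in\mathcal Z_C}\ \mathrm{agr}_C(z,z^*)^p.$$
By Lemma 9, $F_m\ge(1-2/q)(1-2\alpha)^p/A\ge3\kappa$.

Let $C'$ be a child of $C\in G/G_j$, and let $z\in\mathcal Z_{C'}$. The map $(g,u)\mapsto gu$ is a bijection $C'\times U_j\to C$. The root of $z$ lies in $C'$, so $z(gu,\cdot)$ is the transport of $z(g,\cdot)$ along the word for $u$. Hence
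$$\mathrm{agr}_C(z,z^*)\ge\mathrm{agr}_{C'}(z,z^*)-\beta(C'),$$
where $\beta(C')$ is the sum of the losses of Lemma 8 along that word, averaged over $g\in C'$ and $u\in U_j$.

For uniform $C'$, the element $g$ is uniform in $G$. So is its product with any fixed prefix of a word. Thus $\mathbb E_{C'}\beta(C')\le T\beta$.

The map $y\mapsto y^p$ is increasing and $p$-Lipschitz on $[0,1]$. The children's multisets have equal sizes. Together with (4), this gives
$$F_j\ge F_{j+1}-pT\beta-k^{-1/2}.$$
Now $mpT\beta=O(m^4q^{-1/2})=o(1)$ and $mk^{-1/2}\le\kappa/2$. Therefore $F_0\ge2\kappa$. By the choice of $p$, at least a $\kappa$ fraction of $\mathcal Z_G$ has
$$\mathrm{agr}_G(z,z^*)>1-3\alpha=1-\rho/2.\tag{5}$$

Output the local words $g\mapsto z(g\omega^{-1},\omega)$ for all $z\in\mathcal Z_G$ and $\omega\in\Omega$. Averaging (5) over $\omega$ shows that one of them is within $\rho/2$ of $X$.

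No candidate satisfies (5) for two words at distance greater than $\rho$. So a family of supported words at such pairwise distances has size at most $1/\kappa$. This proves Proposition 7. ∎

## 5. Proof of Theorem 1

### 5.1 Parameters

Put $\varepsilon'=\varepsilon/10$ and $k=\lceil2/\varepsilon\rceil$. Choose $\xi\in(0,1)$ with $(1+\xi)^6\le1+\varepsilon'/R$. Let $\ell_4$ be the list size $\ell'$ of Fact D. Apply Fact C four times, in the order shown.

| Code | Input list size | Output list size | Radius |
|---|---|---|---|
| 4 | $\ell_4$ | $\ell_3$ | $\rho_4$ |
| 3 | $\ell_3$ | $\ell_2$ | $\rho_3$ |
| 2 | $\ell_2$ | $L$ | not needed |
| 1 | $1$ | $1$, by its distance | $\rho_1$ |

Put $\rho_{\rm out}=\rho_3\rho_4/2$. Choose a constant $\lambda$ that satisfies Fact D with $\delta_{\rm out}=\rho_{\rm out}$ and has $\lambda^2/(7\varepsilon')^2\le\rho_{\rm out}$. Take it small enough that Fact D applies to the degree given by Fact A. Fix the resulting inner code, with message length $a'$ divisible by the symbol length of Code 4.

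Let $m$ be maximal with $M:=|G|\le n/K^{c_2}$, where $c_2$ is a sufficiently large absolute constant. Then $m\ge2$, $M$ is a power of four, and $K^{c_2}\le n/M\le K^{O(1)}$.

Identify $G$ with $\{0,1\}^{\log M}$ by the indexing in Section 4.1. Identify $\mathbb Z_{\sqrt M}^2$ with the same set by interleaving the bits of the two coordinates, least significant bits first. Order this set lexicographically.

We use the following operation on words of length $M$ whose symbols are long bit strings. To **spread with error $\eta$**, take a piece code of radius $\rho$ and the maps $\pi_1,\dots,\pi_\Delta$ of Fact A with singular value at most $\rho\sqrt\eta/2$. Encode symbol $i$ into $\Delta$ pieces and send piece $e$ to output position $\pi_e(i)$. By sampling:

> (S) If at most a $\rho/2$ fraction of output positions is marked, then at most an $\eta$ fraction of input symbols have more than a $\rho$ fraction of their pieces in marked positions.

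We will have $1/\eta\le K^{O(1)}$. We choose $c_2$ so that symbols have at least $\Delta^2$ bits, as a piece code requires.

### 5.2 The code

Put $\delta_0=\delta_1/3$. For a message $x$, form the following words.

- **$X^0$.** Take the chain of $x$. Stretch each $h_j$ with $j\ge1$ to length $n_1$ by repeating each bit $K^{j-1}$ times consecutively. Cut $h_0$ and each stretched string into $M$ equal segments. Symbol $i$ of $X^0$ consists of all the $i$-th segments.
- **$X^1$.** Spread $X^0$ with Code 1 and error $\delta_0$.
- **$X^2$.** For each view $v$, encode $X^1|_v$, in index order, with a systematic form of Code 2. Pad each symbol of $X^1$ to whole field symbols first. Distribute the parity symbols evenly among the positions of $v$, padding with zeros. Then $X^2(g)$ consists of $X^1(g)$ and its shares from its two views.
- **$X^3$.** Spread $X^2$ with Code 3 and error $q^{-17}$.
- **$X^4$.** Encode each symbol of $X^3$ with Code 4 into $r^2$ pieces of $a'$ bits, where $r$ is odd. Regard the pieces as $N=Mr^2$ symbols, indexed by $\mathbb Z_{\sqrt M}^2\times\mathbb Z_r^2\cong\mathbb Z_{r\sqrt M}^2$.

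Finally, $\mathrm{Enc}(x)$ is the AEL encoding of $X^4$, using the fixed inner code and the constant-degree graph on $\mathbb Z_{r\sqrt M}^2$.

Every step is $\mathbb F_2$-linear. The word $X^4$ has at most
$$n(1+J/K)(1+\xi)^3(1+2\xi)\le n(1+\xi)^6$$
bits. So the rate is at least $R$, the alphabet is constant, and $N=\Theta(n)$.

**Lemma 10.** From a local word within distance $\delta_0$ of $X^0$, we can efficiently construct a handle for the chain.

*Proof.* The word gives copies of $h_0$ and of each stretched string, each with error fraction at most $\delta_0$. Arrange the copy of the $j$-th stretched string as an $n_j\times K^{j-1}$ table.

The row majority is wrong in at most a $2\delta_0$ fraction of the rows. At most a $\delta_0$ fraction of the entries differ from their row majority. Column search therefore finds a column within $\delta_0$ of the majority string. This column is a local word within $3\delta_0=\delta_1$ of $h_j$. Apply Proposition 4. ∎

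**Distance.** Let $x\ne0$. Then $X^0$ has relative weight greater than $\delta_0$. Otherwise Lemma 10, applied to the zero word, would return both $x$ and $0$.

By (S) and the distance of piece codes, $X^1$ has weight greater than $\rho_1/2$. So does $X^2$. Since $\rho_1/2>q^{-17}$, (S) shows that $X^3$ has weight greater than $\rho_3/2$. Hence $X^4$ has weight at least $\rho_{\rm out}$.

Thus (1) holds. Its case $t=1$, $y=c_0$ gives distance at least $1-R-\varepsilon$.

**List size for $\ell=1$.** Suppose $t+1\le k+1$ codewords lie within $1-R-\varepsilon$ of one word. By (1),
$$(t+1)(1-R-\varepsilon)\ge t(1-R-\varepsilon/2).$$
So $t\le2(1-R)/\varepsilon-2$. This excludes $t=k$, and shows that the list has size at most $2/\varepsilon$.

### 5.3 Encoding

**Lemma 11.** Given an oracle for the chain, $\mathrm{Enc}(x)$ can be written in order efficiently, requesting each chain bit only $K^{O(1)}$ times.

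*Proof.* Say a permutation of $\{0,1\}^{\log M}$ has *lag* $d$ if, for every $s$, the first $s$ bits of its output depend only on the first $s+d$ bits of its input. Lags add under composition. The maps of Fact A and their inverses respect reduction modulo powers of two, so they have lag 1. Right multiplication in $G$ respects reduction modulo powers of $t$, so it has lag $35\log q$.

Consider the $r^2$ codeword symbols whose first index is $i\in\mathbb Z_{\sqrt M}^2$. The AEL maps act separately on the two factors of the index set. So these symbols are computable in time $K^{O(1)}$ from $i$ and the symbols $X^0(\pi(i))$, where $\pi$ ranges over a fixed list of $K^{O(1)}$ permutations. Each $\pi$ is composed of three inverse expander maps and one right multiplication by an element of $H_0\cup H_3$. It therefore has lag $d=35\log q+3$.

Run through $i$ in order, and fix one permutation $\pi$ and one level $j$.

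If $n_j\ge M$, each bit of $h_j$ belongs to a single symbol of $X^0$. That symbol is visited once.

If $n_j=2^s<M$, then $X^0(\pi(i))$ uses just the bit of $h_j$ indexed by the first $s$ bits of $\pi(i)$. Cache this bit until its index changes. The values of $i$ that use a given bit form a $2^{-s}$ fraction of all values, and membership depends only on the first $s+d$ bits of $i$. They therefore form at most $2^d=K^{O(1)}$ runs, and the bit is requested once per run. ∎

A bit of $h_j$ is a sum of at most $W$ bits of $h_{j-1}$. It can be computed from $x$ recursively in time $W^jK^{O(1)}$ and space $K^{O(1)}$. By Lemma 11, encoding takes space $K^{O(1)}$ and time
$$K^{O(1)}\sum_{j\le J}n_jW^j\le nK^{O(1)}(DP)^J=nK^{O(1)}(\log n)^{O(\log n/\log K)}.$$
This proves part 3.

### 5.4 Decoding

Suppose $\mathrm{Enc}(x)$ misses at most a $1-R-\varepsilon$ fraction of the input lists. Call a list *good* if it contains the corresponding value arising from $x$. The lists in Steps 1–4 are recomputed on demand, each in time $K^{O(1)}$.

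1. List recover the inner code at each left vertex of the AEL graph. This gives lists of size $\ell_4$ for the symbols of $X^4$. By sampling, all but a $\lambda^2/(7\varepsilon')^2\le\rho_{\rm out}$ fraction are good.
2. List recover Code 4 to get lists of size $\ell_3$ for the symbols of $X^3$. By Markov's inequality, all but a $\rho_3/2$ fraction are good.
3. List recover Code 3 to get lists of size $\ell_2$ for the symbols of $X^2$. By (S), all but a $q^{-17}$ fraction are good.
4. List recover Code 2 on each view $v$ to get $L$ guesses for $X^1|_v$, padding the list if necessary. A view has $q^{15}$ positions. For all but a $q^{-2}$ fraction of the views of each kind, all these positions have good lists. So $X^1$ is supported.
5. Apply Proposition 7 with $\rho=\rho_1/2$. One of the resulting $K^{O(1)}$ local words is within $\rho_1/4$ of $X^1$.
6. For each of these words, undo the first spreading by uniquely decoding Code 1, using zero when decoding fails. By (S), one of the resulting local words is within $\delta_0$ of $X^0$.
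7. Apply Lemma 10 to each of them. One run returns a handle for the chain of $x$.

Other runs may violate the hypothesis of Lemma 10. Discard any run that exceeds the time or space bound proved under that hypothesis. Evaluate each remaining procedure on all positions. Discard it if it returns $\bot$ or exceeds the resource bounds for a handle.

Next verify all defining equations of a chain, including the zero positions. Each bit occurs in at most $DP+1$ equations, so this is efficient. Every survivor is a handle for the chain of some message $x'$.

By Lemma 11 and the total time bound for a handle, we can generate $\mathrm{Enc}(x')$ efficiently. Compare it with the input lists, and keep $x'$ only if it is within radius $1-R-\varepsilon$. Remove duplicates by comparing messages bit by bit, and print the remaining messages.

There are $K^{O(1)}$ candidates, so the whole algorithm is efficient. It outputs exactly the required list, which proves part 2.

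Finally, the words $X^1$ of the messages on this list are supported and have pairwise distances greater than $\rho_1/2$. Proposition 7 bounds their number by a constant. This completes part 1 and the proof of Theorem 1. ∎

## References

- [AEL] N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
- [CM24] J. Cook, D. Moshkovitz. Explicit time and space efficient encoders exist only with random access. CCC 2024.
- [CM25] J. Cook, D. Moshkovitz. Time and space efficient deterministic decoders. STOC 2025; ECCC TR24-110.
- [CM26] J. Cook, D. Moshkovitz. Time and space efficient deterministic list decoding. ITCS 2026.
- [CWS] Y. Chen, M. Welling, A. Smola. Super-samples from kernel herding. UAI 2010.
- [CY] G. Cohen, T. Yankovitz. Asymptotically-good RLCCs with $(\log n)^{2+o(1)}$ queries. CCC 2024.
- [CZ] Y. Chen, Z. Zhang. Explicit folded Reed–Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. arXiv:2408.15925.
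- [DHIP] Y. Dikstein, M. Hopkins, R. Impagliazzo, T. Pitassi. High rate efficient local list decoding from HDX. arXiv:2601.22535.
- [FRW] D. Fathollahi, N. Ron-Zewi, M. Wootters. Time- and space-efficient list decoding up to capacity. arXiv:2608.15937.
- [GUV] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. J. ACM, 2009.
- [HLW] S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. Bull. AMS, 2006.
- [HW] B. Hemenway, M. Wootters. Linear-time list recovery of high-rate expander codes. arXiv:1503.01955.
- [JMST] F. G. Jeronimo, T. Mittal, S. Srivastava, M. Tulsiani. Explicit codes approaching generalized Singleton bound using expanders. arXiv:2502.07308.
- [KM] V. M. Kumar, G. Mon. Relaxed local correctability from local testing. STOC 2024.
- [KMRS] S. Kopparty, O. Meir, N. Ron-Zewi, S. Saraf. High-rate locally correctable and locally testable codes with sub-polynomial query complexity. J. ACM, 2017.
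- [KO] T. Kaufman, I. Oppenheim. Construction of new local spectral high dimensional expanders. STOC 2018.
- [KRSW] S. Kopparty, N. Ron-Zewi, S. Saraf, M. Wootters. Improved decoding of folded Reed–Solomon and multiplicity codes. arXiv:1805.01498.
- [Mos] D. Moshkovitz. Coding theory in almost linear time and sublinear space. Talk, Simons Institute, April 2024.
- [Spi] D. Spielman. Linear-time encodable and decodable error-correcting codes. IEEE Trans. Inf. Theory, 1996.
- [ST] S. Srivastava, M. Tulsiani. List decoding expander-based codes up to capacity in near-linear time. arXiv:2504.20333.
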